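\documentclass[10pt,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\bw}{\bigwedge}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Quadratic normality of sixfolds in $\p^9$ and alternating $3$-forms}
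\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth nondegenerate sixfold in $\p^9$ fails to be quadratically normal if and only if it is a Peskine variety, that is, the degeneracy locus of an alternating $3$-form in ten variables. This solves the classification problem in Zak's conjecture on $k$-normality for $k=2$ in codimension three. Among the cases with $k\ge 2$ and codimension at least three, it is the only one that lies outside the range of Hartshorne's conjecture on complete intersections.

We also show that a smooth sixfold in $\p^9$ whose trisecant lines do not fill the space is contained in a quadric.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X\subset\p^{n+c}$ be a smooth nondegenerate complex variety of dimension $n$ and codimension $c\ge2$. It is called \emph{$k$-normal} if the hypersurfaces of degree $k$ cut a complete linear system on it, i.e.\ if $H^1(\II_X(k))=0$. Zak conjectured that $X$ is $k$-normal when $n>(k+1)(c-1)$, and that the exceptions on the \emph{boundary} $n=(k+1)(c-1)$ can be classified \cite[Conjecture 1]{Z2}. For $k=1$ these are his theorem on linear normality and his classification of the four Severi varieties \cite{Z1}.

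For $k\ge2$ two families of boundary examples are known, both with $k=2$. The first consists of the Palatini scrolls in $\p^5$. The second comes from a $3$-form $\omega\in\bw^3V^*$ on a vector space $V$ of dimension $10$. Contraction with $\omega$ gives a skew-symmetric map
\[
\phi_\omega\colon\TTT_{\p(V)}(-1)\to\Omega^1_{\p(V)}(2),
\]
whose Pfaffians of order $8$ define a subscheme $F_\omega\subset\p(V)$. When $F_\omega$ is smooth of dimension six, as it is for general $\omega$, it is called a \emph{Peskine variety}. De Poi, Faenzi, Mezzetti and Ranestad \cite{DFMR} study $F_\omega$ as the fundamental locus of a congruence of lines of order one, formed by its quadrisecants, and they point out that it lies on Zak's boundary. See also \cite{P,Han}, and \cite{DV} for the relation with hyper-K\"ahler fourfolds.

Our main result, Theorem \ref{main}, says that this construction is the only one.
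\begin{quote}
\emph{A smooth nondegenerate sixfold in $\p^9$ is quadratically normal, unless it is a Peskine variety.}
\end{quote}
Nothing is assumed about the degree, the canonical class or the multisecant lines of the sixfold. It follows that the Peskine varieties form a connected component of the Hilbert scheme of smooth subvarieties of $\p^9$ (Corollary \ref{hilb}).

Hartshorne's conjecture \cite{H} predicts that $X$ is a complete intersection when $n>2c$. This inequality holds in all the boundary cases with $k\ge2$ and $c\ge3$, except for $k=2$, $c=3$. So if Hartshorne's conjecture is true, then the projected Severi varieties and the Peskine varieties exhaust Zak's list in codimension at least three. We do not prove unconditionally that the other boundary cases are empty; see the Problem in Section \ref{sect:class}.

Earlier results on higher normality mostly concern codimension two, see for instance \cite{AO}. Brandigi \cite{Br} treats higher codimension, far from the boundary and under hypotheses on the multisecant lines or on the Chern classes. On the boundary, Peskine and Van de Ven conjectured that the Palatini scrolls are the only smooth threefolds in $\p^5$ that are not quadratically normal. De Poi, Mezzetti and Sierra \cite{DMS} proved that such a threefold has reducible triple curve. For this they interpolate a section of $\OO_X(2)$ along the trisecant lines, and this idea is also our starting point. Peskine \cite{P} obtains the failure of normality from the existence of a congruence of order one. Here we have to go in the opposite direction.

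The proof has two parts. Suppose first that a section $s$ of $\OO_X(2)$ cannot be interpolated along some quadrisecant line. From $s$ we construct a hyperplane section of the double point locus of a general projection, whose singular locus has a component of the triple point locus as a component. This step is modelled on Zak's study of the entry loci of Severi varieties. Subadjunction then shows that $X$ is a Fano variety of index at least two (Proposition \ref{bound}). Index two is excluded by a duality argument (Proposition \ref{eight}), and in index three the $3$-form appears in a free resolution (Theorem \ref{form}).

Suppose instead that $s$ can be interpolated along all the quadrisecants. If the trisecant lines fill $\p^9$, then a trace argument extends $s$ (Lemma \ref{trace}). If they do not, we prove that $X$ lies on a quadric and is quadratically normal (Theorem \ref{notriple}). The corresponding statement for threefolds in $\p^5$ is due to Kwak \cite{Kw}, cf.\ \cite{DMS}.

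Section \ref{sect:aligned} contains the preliminaries on aligned points. The two parts of the proof occupy Sections \ref{sect:exc} and \ref{sect:notriple}. They are combined in Section \ref{sect:class}, and the cases are summarised in Table \ref{table}.

\subsection{Notation}\label{notation}
We work over $\CC$. Throughout, $\dim V=10$ and $X\subset\p(V)$ is a smooth nondegenerate sixfold of degree $d$, with hyperplane class $H$ and normal bundle $\N$. We use the same letter for a point of $\p(V)$ and for a vector representing it. We write $\hat T_x\subset V$ for the affine tangent space to $X$ at $x$, and $\hat\ell\subset V$ for the plane corresponding to a line $\ell$.

By the theorems of Barth and Larsen \cite[\S3.2]{L}, $\Pic X=\mathbb ZH$ and $H^1(\OO_X)=0$. We define the integer $e$ by
\[
\det\N=\OO_X(e),\qquad\text{so that}\qquad K_X=(e-10)H.
\]
By Zak's theorems \cite{Z1}, $X$ is linearly normal and its secant lines fill $\p(V)$. Moreover a hyperplane is tangent to $X$ along a set of dimension at most two; we call this the \emph{tangency bound}. The general linear sections of $X$ of dimension at least two have $H^1(\OO)=0$, so those of positive dimension are linearly normal. Recall also that $X$ is projectively normal as soon as one of these sections is.

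\section{Aligned points on a sixfold}\label{sect:aligned}

\subsection{The schemes of aligned points}
Let $Y_r$ be the scheme of tuples $(\ell,x_1,\dots,x_r)$, where $\ell$ is a line, $x_i\in\ell$, and the divisor $x_1+\dots+x_r$ of $\ell$ is a subscheme of $X$. Let $I_r\to Y_r$ be the universal line, with its projection
\[
\pi_r\colon I_r\to\p(V).
\]
Locally $I_r$ is defined by $3r$ equations in a smooth variety of dimension $17+r$, so its components have dimension at least $17-2r$. The scheme $Y_2$ is the blow-up of $X\times X$ along the diagonal.

For $p\notin X$ put $X_r(p):=\pi_r^{-1}(p)$. Write $V=V_0\oplus\langle p\rangle$ and $x_i=v+t_ip$ with $v\in V_0$. The coordinates $(v,t_1,\dots,t_r)$ embed $X_r(p)$ as a closed subscheme of $\p^{8+r}$, disjoint from $\{v=0\}$. We denote its hyperplane class by $H$ too. The maps $x_i\colon X_r(p)\to X$ and $v\colon X_r(p)\to\p(V_0)$ are finite linear projections.

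Let $E=(E_1,E_2,E_3)$ be forms generating the ideal of $X$ near $x_1,\dots,x_r$. The local equations of $X_r(p)$ say that
\[
E(v+tp)=\Pi(t)\,G(t),\qquad\text{where }\Pi(t):=\prod_{i=1}^r(t-t_i),
\]
for a triple $G$ of polynomials. Equivalently, the divided differences $E[t_1,\dots,t_i]$ of $E(v+tp)$ vanish for $i=1,\dots,r$. Modulo the preceding ones, the $i$-th of them transforms as a section of $x_i^*\N(1-i)$. Hence, if $I_2$, respectively $I_3$, has the expected dimension along the fibre over $p$, adjunction gives
\begin{equation}\label{canonical}
\omega_{I_2}|_{X_2(p)}=\OO(2e-14),\qquad \omega_{I_3}|_{X_3(p)}=\OO(3e-21).
\end{equation}
In the same way $G(t_i)$ defines a section
\[
\nu_i\in H^0\bigl(X_r(p),x_i^*\N(-r)\bigr),
\]
which vanishes exactly where the divisor $x_i+(x_1+\dots+x_r)$ is contained in $X$.

\begin{theorem}[Gruson--Peskine \cite{GP}]\label{GP}
For general $p\in\p(V)$, the scheme $X_r(p)$ is empty or smooth of pure dimension $8-2r$. The same holds for the scheme $\bar X_r(p)$ of unordered divisors of degree $r$ contained in $X$ and in a line through $p$.
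\end{theorem}

\begin{rema}\label{distinct}
At a point where $t_i=t_j$, the vector $\partial/\partial t_i-\partial/\partial t_j$ does not change $\Pi$ to first order, so it is tangent to $X_r(p)$. Therefore the $x_i$ are distinct at the general point of any generically reduced component of $X_r(p)$. In particular, a quadrisecant line through a general point meets $X$ in four distinct reduced points.
\end{rema}

\subsection{Tangent spaces}

\begin{lemma}\label{tangent}
Let $p\notin X$, $r\ge2$ and $y=(\ell,x_1,\dots,x_r)\in X_r(p)$. There is a vector space $\R_y$ of polynomials $\eta(t)\in V^*[t]$ of degree at most $r-2$ such that
\[
\dim T_yX_r(p)=8-2r+\dim\R_y,
\]
and which has the following properties.
\begin{enumerate}
\item\label{t1} The covector $\eta(t_i)$ vanishes on $\hat T_{x_i}$.
\item\label{t2} The coefficient of $t^{r-2}$ in $\eta$ annihilates the image of $d\pi_r$ at $y$. If this coefficient is zero, then $t\eta\in\R_y$.
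\item\label{t3} Suppose that the $x_i$ are distinct, and let $K_i:=(\hat T_{x_i}+\hat\ell)/\hat\ell\subset V/\hat\ell$. Then $\eta\mapsto(\eta(t_i)/\Pi'(t_i))_i$ identifies $\R_y$ with the kernel of the sum map $\bigoplus K_i^\perp\to(V/\hat\ell)^*$. If $q=v+tp$ is different from the $x_i$, then the annihilator of the image of $d\pi_r$ at the point $(y,q)\in I_r$ is $\{\eta(t)\mid\eta\in\R_y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The linearised equations of $I_r$ are
\[
dE(\dot v)+t\,dE(\dot p)+\sum_i\dot t_i\,\frac{\Pi}{t-t_i}\,G\equiv0\pmod\Pi,
\]
and those of $X_r(p)$ are obtained by setting $\dot p=0$. The space $(\CC[t]/\Pi)^3$ is self-dual under the sum of residues $\Res(\psi\cdot\psi'\,dt/\Pi)$. To an element $\psi$ we associate $\eta:=\psi\cdot dE$, reduced modulo $\Pi$. This map is injective, because $dE$ has rank three. Now $\psi$ is orthogonal to the terms in $\dot t_i$ if and only if $\psi(t_i)\cdot G(t_i)=0$ for all $i$. Granted this, and since $dE(p)\equiv\Pi'G$, it is orthogonal to the terms in $\dot v$ if and only if $\deg\eta\le r-2$. These conditions define $\R_y$. The pairing of $\psi$ with $t\,dE(\dot p)$ is the coefficient of $t^{r-2}$ in $\eta(\dot p)$. This proves the dimension formula, \eqref{t1} and \eqref{t2}.

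If the $t_i$ are distinct, the condition $\psi(t_i)\cdot G(t_i)=0$ means that $\eta(t_i)$ vanishes at $p$, and the first claim of \eqref{t3} is Lagrange interpolation. The first-order deformations of $\ell$ induced by $Y_r$ are the maps $\varphi\in\Hom(\hat\ell,V/\hat\ell)$ with $\varphi(x_i)\in K_i$. A covector $\zeta$ kills all the vectors $\varphi(q)$ if and only if $q\otimes\zeta=\sum x_i\otimes\zeta_i$ with $\zeta_i\in K_i^\perp$. This says that $\zeta=\sum\zeta_i$ and $\sum(t-t_i)\zeta_i=0$, that is, $\zeta=\eta(t)/\Pi(t)$ with $\eta\in\R_y$.
\end{proof}

\subsection{Interpolation along the trisecant lines}\label{interp}
Fix $s\in H^0(\OO_X(2))$. We say that $s$ \emph{extends} if it is the restriction of a quadratic form on $V$. For $y=(\ell,x_1,x_2,x_3)\in Y_3$ there is a unique quadratic form $Q_y$ on $\hat\ell$ that agrees with $s$ on the divisor $x_1+x_2+x_3$. Evaluating it at the points of $\ell$, we get a section
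\[
a\in H^0\bigl(I_3,\pi_3^*\OO(2)\bigr).
\]
On $X_3(p)$ it is the divided difference $s[t_1,t_2,t_3]$. The fibres of $\pi_3$ are projective, so $a$ is locally constant on them. Consequently, near a point at which $\pi_3$ is smooth, $a$ is the pull-back of a germ of holomorphic section of $\OO_{\p(V)}(2)$.

\begin{defi}
A point $(\ell,x_1,\dots,x_4)\in Y_4$ is \emph{$s$-exceptional} if no quadratic form on $\hat\ell$ agrees with $s$ on $x_1+\dots+x_4$.
\end{defi}

\begin{lemma}\label{fill}
If $Y_4$ has an $s$-exceptional point, then so does $X_4(p)$ for general $p$. In particular no cubic contains $X$.
\end{lemma}

\begin{proof}
The condition is open, and it implies $\ell\not\subset X$. On $X_4(p)$ it reads $s[t_1,t_2,t_3,t_4]\ne0$. This divided difference is a section of $\OO(-1)$, so it vanishes on each component of positive dimension. Thus $\pi_4$ is quasi-finite on a nonempty open set of exceptional points of $I_4$, and this set has dimension at least $9$. A cubic through $X$ would contain all the quadrisecant lines.
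\end{proof}

\begin{lemma}\label{trace}
Suppose that $Y_4$ has no $s$-exceptional point. Let $Z$ be either $\p(V)$ or a quadric containing $X$, and suppose that a component $I$ of $I_3$ maps onto $Z$. Then $s$ extends.
\end{lemma}

\begin{proof}
As $X$ is nondegenerate, $Z$ is integral and normal. Give $I$ its reduced structure, and let $I\to S\to Z$ be the Stein factorisation. The section $a$ descends to $S$. Its trace, divided by the degree of $S\to Z$, is a section of $\OO_Z(2)$, hence the restriction of a quadratic form $Q$. The value of $Q$ at any point of $Z$ is a weighted average of the values of $a$ above that point.

Let $x\in X$, and let $(y,x)\in I$ with $y=(\ell,x_1,x_2,x_3)$. Either $x$ is one of the $x_i$, or $(\ell,x_1,x_2,x_3,x)$ is a point of $Y_4$, which is not exceptional. In both cases $Q_y(x)=s(x)$. Hence $Q|_X=s$.
\end{proof}

\subsection{Fano sixfolds}\label{fano}
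Suppose $e\le9$. By Kodaira vanishing, $R:=\bigoplus_lH^0(\OO_X(l))$ is a Gorenstein ring with canonical module $R(e-10)$. So its Hilbert series is $\sum_{i=0}^{e-3}h_iz^i/(1-z)^7$, with $h_i=h_{e-3-i}$, $h_0=1$, $h_1=3$ and $\sum h_i=d$. We get
\begin{equation}\label{sections}
h^0(\OO_X(2))=49+h_2,\qquad h^0(\OO_X(3))=168+7h_2+h_3.
\end{equation}
The spaces of quadrics and of cubics of $\p(V)$ have dimensions $55$ and $220$. If $e\le6$, then $h_2\le3$, and $X$ lies on a quadric.

\section{Sixfolds with an exceptional quadrisecant}\label{sect:exc}

In this section we assume that $Y_4$ has an $s$-exceptional point, for some $s\in H^0(\OO_X(2))$. Using Lemma \ref{fill}, we fix a general point $p$ and an $s$-exceptional point $y=(\ell,x_1,\dots,x_4)\in X_4(p)$. We denote by $y_i\in Y_3$ the point obtained by omitting $x_i$.

\subsection{The neighbourhood of a general quadrisecant}\label{nbhd}
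By Theorem \ref{GP} we have $\R_y=0$. By Lemma \ref{tangent} and Remark \ref{distinct}, there is then a decomposition into planes
\[
V/\hat\ell=T_1\oplus\dots\oplus T_4,\qquad K_i=\bigoplus_{j\ne i}T_j.
\]
The scheme $Y_4$ is smooth at $y$, with tangent space $\bigoplus_iu_i\otimes T_i$, where $u_i\in\hat\ell^*$ vanishes at $x_i$. So $x_i\colon Y_4\to X$ is a submersion at $y$, with kernel $u_i\otimes T_i$, and $\pi_4$ is a local isomorphism at $(y,q)$ for $q\in\ell\setminus X$.

Likewise $\R_{y_i}=0$, and $\pi_3$ is smooth at $(y_i,q)$ for all $q\in\ell\setminus\{x_j\mid j\ne i\}$, including $q=x_i$. By \S\ref{interp}, $a$ defines a holomorphic section $a_i$ of $\OO_{\p(V)}(2)$ on a neighbourhood of $\ell\setminus\{x_j\mid j\ne i\}$.

\begin{prop}\label{one}
We have $h^1(\II_X(2))=1$, and so $h^0(\OO_X(2))=56$.
\end{prop}

\begin{proof}
The section $s$ does not extend. The sections $s'$ for which $y$ is not $s'$-exceptional form a hyperplane, and we show that they all extend. Let $a_i'$ be the holomorphic sections attached to such an $s'$.

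Let $B$ be the set of points near $y$ in $Y_4$ that are not $s'$-exceptional. For each $i$ it is defined by the equation $a'_i(x_i)=s'(x_i)$, so it is a union of local fibres of $x_i\colon Y_4\to X$. The tangent spaces to these four fibrations span $T_yY_4$. Moving successively along their fibres, we see that $B$ is a neighbourhood of $y$.

It follows that the four sections $a'_i$ coincide near $\ell\setminus X$. They glue to a holomorphic section of $\OO(2)$ on a neighbourhood of the whole line $\ell$. Such a section is a quadratic form: filtering by the order of vanishing along $\ell$, the space of these germs has dimension at most $3+16+36=55$. Finally $a'_1$ agrees with $s'$ on an open subset of $X$ containing $x_1$, so $s'$ extends.

The last assertion holds because no quadric contains $X$, by Lemma \ref{fill}.
\end{proof}

\subsection{A singular hyperplane section of the double point locus}\label{double}
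Let $A$ and $A'$ be the components of $X_3(p)$ containing $y_4=(\ell,x_1,x_2,x_3)$ and $y_3=(\ell,x_1,x_2,x_4)$. They are smooth surfaces. Let $f\colon X_3(p)\to X_2(p)$ be the finite map forgetting the last point. Then $f(A)$ and $f(A')$ meet at $(\ell,x_1,x_2)$, and they lie in the same component $W$ of $X_2(p)$, which is a smooth fourfold. Since $X_4(p)$ is finite, $A$ is the normalisation of $f(A)$.

The map $\pi_3$ is smooth along $A$, so near $A$ the section $a$ is the pull-back of the germ of $a_4$ at $p$. Subtracting a quadratic form from $s$, we may assume that
\[
a_4(p)=0,\qquad da_4(p)=0.
\]
Then $a$ vanishes on $A$. Since $y$ is exceptional, $a$ is a \emph{nonzero} constant $\alpha$ on $A'$. Put
\[
\lambda:=s[t_1,t_2]\in H^0(\OO_W(1)).
\]

\begin{lemma}\label{singular}
The surface $f(A)$ is an irreducible component of the set $\{\lambda=d\lambda=0\}\subset W$.
\end{lemma}

\begin{proof}
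Let $y'=(\ell',x_1',x_2',x_3')$ be a general point of $A$. The form $Q_{y'}$ agrees with $a_4$ on $\hat\ell'$ near $p$, so it has a double zero at $p$. Hence $Q_{y'}(v+tp)$ does not depend on $t$, and $\lambda$ vanishes at $f(y')$.

Modulo the Euler vector, a tangent vector to the cone over $W$ at $f(y')$ has the form $\dot x_1'=\dot x_2'=w$, with $w\in\hat T_{x_1'}\cap\hat T_{x_2'}$. So we have to show that $ds_{x_1'}(w)=ds_{x_2'}(w)$. Write $x_3'=\mu_1x_1'+\mu_2x_2'$, with $\mu_1+\mu_2=1$ and $\mu_1\mu_2\ne0$. Consider the nearby triples $(z_1,z_2,z_3)$ in the cone over $X$ that satisfy the same linear relation. They form a manifold, because $\hat T_{x_1'}+\hat T_{x_2'}=V$. The interpolating form is quadratic, so on this manifold
\[
\mu_1s(z_1)+\mu_2s(z_2)-s(z_3)=\mu_1\mu_2\,a_4(z_1-z_2).
\]
Differentiate along the tangent vector $(\mu_2w,-\mu_1w,0)$. Since $x_1'-x_2'$ is a multiple of $p$, the derivative of the right-hand side is zero. This gives the required equality.

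Suppose now that $f(A)$ lies in an irreducible set of dimension at least three on which $\lambda=d\lambda=0$. This set meets the surface $f(A')$. As $W$ is a smooth fourfold, the intersection contains a curve. The preimage of this curve in $A'$ meets the hyperplane $t_3=t_1$. At such a point $E[t_1,t_1]=E[t_1,t_1,t_2]=0$, so $\partial/\partial t_1$ is tangent to the cone over $W$. But
\[
\partial\lambda/\partial t_1=s[t_1,t_1,t_2]=\alpha\ne0,
\]
which is a contradiction.
\end{proof}

We shall use Kawamata's subadjunction \cite{Ka} in the following form.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{FH}}]\label{subadj}
Let $\Delta$ be an effective $\QQ$-divisor on a smooth projective variety $W$. Let $S\subset W$ be a log canonical centre: the pair $(W,\Delta)$ is log canonical at the generic point of $S$, and $S$ is the centre of a divisor of discrepancy $-1$. Let $\tilde S$ be the normalisation of $S$. Then $(K_W+\Delta)|_{\tilde S}-K_{\tilde S}$ is the sum of an effective divisor and of the push-forward of a nef divisor from a birational model.
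\end{theorem}

\begin{prop}\label{bound}
We have $e\in\{7,8\}$ and $h_2=7$.
\end{prop}

\begin{proof}
By Lemma \ref{singular}, $D:=\{\lambda=0\}$ is a divisor of multiplicity at least two along $f(A)$. Near the generic point of $f(A)$, it is smooth outside $f(A)$. Let $\tau\le1$ be its log canonical threshold at that point. Then $f(A)$ is a log canonical centre of $(W,\tau D)$. For $\tau<1$ this is because the pair is locally klt outside $f(A)$. For $\tau=1$ one sees it by blowing up $f(A)$, which has codimension two.

Intersecting the divisor of Theorem \ref{subadj} with $H$ and using \eqref{canonical}, we get
\[
3e-21\le2e-14+\tau.
\]
Hence $e\le8$. By Proposition \ref{one} and \eqref{sections} we have $h_2=7$, and this excludes $e\le6$.
\end{proof}

\subsection{Index two}

\begin{prop}\label{eight}
The case $e=8$ does not occur.
\end{prop}

\begin{proof}
Suppose $e=8$. Then $h_2=h_3=7$, so $h^0(\OO_X(3))=224$ and $h^1(\II_X(3))=4$. Hence there are six independent linear forms $l_1,\dots,l_6$ and cubics $C_1,\dots,C_6$ with $l_is=C_i$ on $X$. The $l_i$ depend only on the class of $s$ in $H^1(\II_X(2))$, so we may assume that $p$ is general with respect to them.

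The projection $\theta:=(l_1:\dots:l_6)\colon X\dashrightarrow\p^5$ has image of dimension at least four. Indeed, a hyperplane tangent to the image at a general point pulls back to a hyperplane tangent to $X$ along the fibre, and the tangency bound applies.

\smallskip
\emph{The image of $A$ in $\p(V_0)$ lies in a $\p^4$.} Near $p$ consider
\[
\Phi:=(C_1-l_1a_4:\dots:C_6-l_6a_4).
\]
Let $y'\in Y_3$ be a trisecant line close to one of the lines of $A$. On it the components of $\Phi$ are the cubic forms $C_i-l_iQ_{y'}$. They vanish on the same divisor of degree three, so they are proportional. If $y'$ is close to $y_4$ and has a fourth point $x_4'\in X$ close to $x_4$, then their values at $x_4'$ are
\[
l_i(x_4')\cdot(s-Q_{y'})(x_4'),
\]
and the second factor is not zero. Thus $\Phi(p')=\theta(x_4')$, where $x_4'$ is the fourth point of the quadrisecant close to $y$ through $p'$. By \S\ref{nbhd} the map $p'\mapsto x_4'$ is a submersion. So $\Phi$ is holomorphic at the general point $p$, of rank at least four. It is constant on all the lines of $A$. Their directions therefore lie in $\ker d\Phi_p$, which has dimension at most five.

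\smallskip
\emph{The normal bundle.} Let $\bar A$ be the component of $\bar X_3(p)$ dominated by $A$. The coefficients of $\Pi$ embed it in the total space of $\OO(1)\oplus\OO(2)\oplus\OO(3)$ over $\p(V_0)$. Let $\rho\colon\D\to\bar A$ be the universal divisor $\{\Pi(t)=0\}$. It is flat of degree three, it maps to $X$, and $\omega_{\D/\bar A}=\OO_\D(2)$.

The normal bundle of $\bar A$ in the total space is $\rho_*\N$. The vertical tangent bundle is $\rho_*\OO_\D(3)$, and up to sign it maps to $\rho_*\N$ by multiplication by $G$. By Remark \ref{distinct}, $G$ is a nowhere vanishing section of $\N(-3)$ on $\D$. Hence $\bar A\to\p(V_0)$ is an immersion, with normal bundle
\[
\mathcal B=\rho_*\M,\qquad\M:=\N|_\D/\OO_\D(3).
\]
The bundle $\M$ has rank two and determinant $\OO(5)$. By duality for $\rho$,
\[
\mathcal B^*\simeq\rho_*\bigl(\M^*(2)\bigr)\simeq\mathcal B(-3).
\]
As $\bar A$ maps into a $\p^4\subset\p^8$, the bundle $\OO(1)^{\oplus4}$ is a direct summand of $\mathcal B$. By the self-duality, so is $\OO(2)^{\oplus4}$. The Krull--Schmidt theorem now shows that $\mathcal B$ has rank at least eight. But its rank is six.
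\end{proof}

\subsection{The $3$-form}

\begin{theorem}\label{form}
If $Y_4$ has an $s$-exceptional point for some $s\in H^0(\OO_X(2))$, then $X=F_\omega$ for some $\omega\in\bw^3V^*$.
\end{theorem}

\begin{proof}
By Propositions \ref{bound} and \ref{eight}, $e=7$ and $(h_0,\dots,h_4)=(1,3,7,3,1)$. Put $P:=\Sym V^*$. By \eqref{sections} and Lemma \ref{fill}, the map $P\to R$ is bijective in degrees $0$, $1$ and $3$, and injective with one-dimensional cokernel in degree $2$.

Let $0\to L_3\to L_2\to L_1\to L_0$ be the minimal free resolution of $R$ over $P$. Since $R$ is Gorenstein, it is self-dual, with $L_{3-i}\simeq L_i^*(-7)$. There are no relations of degree at most two. So the generators of $L_1$, $L_2$, $L_3$ have degrees at least $3$, $4$, $5$. By duality, those of $L_2$, $L_1$, $L_0$ have degrees at most $4$, $3$, $2$. The resolution is therefore
\[
0\to P(-7)\oplus P(-5)\to P(-4)^{10}\to P(-3)^{10}\to P\oplus P(-2)\to R\to0.
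\]
No cubic contains $X$, so the component $P(-3)^{10}\to P(-2)$ is given by ten independent linear forms. By duality, so is the component $P(-5)\to P(-4)^{10}$. We sheafify, twist by $\OO(4)$ and use the Euler sequence at both ends. The result is an exact sequence
\begin{equation}\label{resolution}
0\to\OO(-3)\to\TTT_{\p(V)}(-1)\xrightarrow{\ \phi\ }\Omega^1_{\p(V)}(2)\to\II_X(4)\to0.
\end{equation}
The map $\phi$ is induced by a square matrix of linear forms, that is, by a trilinear form $\omega(x,u,u')$ on $V$. This form vanishes for $u=x$ and for $u'=x$, so it is alternating, and $\phi=\phi_\omega$.

By \eqref{resolution}, $\phi_\omega$ has rank eight exactly outside $X$. So $F_\omega$ has codimension three, and by \cite{BE} the cokernel of $\phi_\omega$ is $\II_{F_\omega}(4)$, cf.\ \cite[\S4.5]{DFMR}. Hence $\II_{F_\omega}\simeq\II_X$. In codimension at least two, this implies $F_\omega=X$.
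\end{proof}

\section{Sixfolds without apparent triple points}\label{sect:notriple}

In this section we assume that $\pi_3$ is not surjective, i.e.\ that the trisecant lines do not fill $\p(V)$.

\begin{theorem}\label{notriple}
If the trisecant lines of $X$ do not fill $\p(V)$, then $X$ lies on a quadric and is quadratically normal.
\end{theorem}

We first compute with the double point class. We then distinguish two cases, according to the dimension of $\pi_3(I_3)$.

\subsection{The double point class}
Let $p$ be general, so that $X_2(p)\ne\emptyset$ and $X_3(p)=\emptyset$. Put $\delta:=x_{1*}[X_2(p)]\in H^4(X,\QQ)$. The double point formula \cite[\S9.3]{F} and the self-intersection formula give
\[
\delta=(d+e-1)H^2-c_2(\N),\qquad c_3(\N)=dH^3.
\]
Therefore
\begin{equation}\label{chern}
\begin{aligned}
c_2(\N(-2))&=(d-3e+11)H^2-\delta,\\
c_3(\N(-2))&=2H\delta-(d-2e+6)H^3.
\end{aligned}
\end{equation}
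The sections $\nu_1,\nu_2$ do not vanish on $X_2(p)$.

\begin{lemma}\label{connected}
All the fibres of $\pi_2$ are connected.
\end{lemma}

\begin{proof}
By Stein factorisation it is enough to consider general $p$. Each component of $X_2(p)$ meets the hyperplane $t_1=t_2$. As $X_2(p)$ is smooth, each component is then stable under the exchange of $x_1$ and $x_2$. The images of two components are fourfolds in $\p(V_0)=\p^8$, so they meet. Since $X_3(p)=\emptyset$, two points with the same image are equal up to the exchange. So the two components coincide.
\end{proof}

\begin{lemma}\label{seven}
If $e\le7$, then $X$ lies on a quadric.
\end{lemma}

\begin{proof}
By \S\ref{fano} we may assume $e=7$, so that $(h_0,\dots,h_4)=(1,3,d-8,3,1)$. Write $c_i=c_i(\N)$, and let
\[
\kappa_2=c_1^2-2c_2,\qquad\kappa_4=c_1^4-4c_1^2c_2+2c_2^2+4c_1c_3
\]
be the power sums of the Chern roots. Comparing the Hilbert polynomial with the Hirzebruch--Riemann--Roch formula, we get
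\begin{align*}
14&=\sum_ih_i(i-2)^2=\frac1{12}H^4(\kappa_2-3H^2),\\
38&=\sum_ih_i(i-2)^4=\frac1{48}H^2(\kappa_2-3H^2)^2-\frac1{120}H^2(\kappa_4-3H^4).
\end{align*}
So $H^4c_2=23d-84$ and $2H^2c_2^2=7d^2+795d-4404$. Equivalently,
\[
H^4\delta=d^2-17d+84,\qquad 2H^2\delta^2=2d^3-61d^2+651d-2388.
\]
By \eqref{chern},
\begin{equation}\label{triple}
H\cdot\delta\cdot c_3(\N(-2))=(d-11)(d-12)(d-13).
\end{equation}
This number is zero, because $\nu_1$ does not vanish. Hence $h_2\le5$ and $h^0(\OO_X(2))\le54$.
\end{proof}

\subsection{Trisecant locus of codimension at least two}

\begin{prop}\label{small}
If $\dim\pi_3(I_3)\le7$, then $X$ is projectively normal and lies on a quadric.
\end{prop}

\begin{proof}
We find two quadratic relations for $\delta$.

The scheme $X_2(p)$ lies in the total space of $\OO_X(1)$, with base point $x_1$ and fibre coordinate $t_2$. Its normal bundle there is $x_2^*\N(-1)$, and the vertical tangent bundle $\OO(1)$ maps to it by $\nu_2$. Since $X_3(p)=\emptyset$, the map $x_1\colon X_2(p)\to X$ is an embedding, with normal bundle $x_2^*\N(-1)/\OO(1)$. The self-intersection formula reads
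\begin{equation}\label{first}
x_1^*\delta+x_2^*\delta=(d-2e+6)H^2.
\end{equation}
Let $v\colon X\to\p^8$ be the projection from $p$. By \cite[\S9.3]{F}, the correspondence $X_2(p)$ acts on cohomology by $x_{1*}x_2^*\gamma=v^*v_*\gamma-(dH^2-\delta)\gamma$. So pushing \eqref{first} forward by $x_1$ gives
\begin{equation}\label{firstbis}
\delta^2\equiv(d-e+3)H^2\delta\pmod{\QQ H^4}.
\end{equation}

Next, a general line $L$ is disjoint from $X$ and from $\pi_3(I_3)$. The fivefold $\pi_2^{-1}(L)$ is the double point scheme of the projection from $L$, so its class pushes forward under $x_1$ to $(d-e+2)H$. The section $\nu_1=E[t_1,t_1,t_2]$ is homogeneous of degree two in $p$. It is thus a nowhere vanishing section of $x_1^*\N(-2)\otimes\pi_2^*\OO_L(2)$ on $\pi_2^{-1}(L)$. Pushing forward the third Chern class of this bundle, we get
\begin{equation}\label{second}
(d-e+2)H\,c_3(\N(-2))+2\delta\,c_2(\N(-2))=0.
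\end{equation}
By \eqref{chern} this gives $\delta^2\equiv(2d-4e+13)H^2\delta$ modulo $\QQ H^4$. Comparing with \eqref{firstbis} and using the hard Lefschetz theorem, we conclude that either $d=3e-10$, or $\delta\in\QQ H^2$.

Let $C\subset\p^4$ be a general curve section of $X$, so that $2p_a(C)-2=d(e-5)$. Let $\Gamma\subset\p^3$ be a general hyperplane section of $C$, with Hilbert function $h_\Gamma$. By linear normality, the quadrics containing $\Gamma$ lift to quadrics containing $X$. We recall from Castelnuovo theory \cite[Chapter 3]{Ha} that
\begin{gather*}
h_\Gamma(i+j)\ge\min\{d,\,h_\Gamma(i)+h_\Gamma(j)-1\},\\
p_a(C)\le\sum_{i\ge1}\bigl(d-h_\Gamma(i)\bigr),
\end{gather*}
and that equality in the second line implies that $C$ is projectively normal. Put $m:=e-4$.

Suppose $d=3e-10=3m+2$. Then $p_a(C)=3\binom m2+m$. This is exactly the bound given by $h_\Gamma(i)\ge\min\{d,3i+1\}$. So $C$ is projectively normal and $h_\Gamma(2)\le7$, and we are done.

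Suppose $\delta\in\QQ H^2$. By \eqref{first}, $2\delta=(d-2e+6)H^2$, and this class is not zero. Then $c_3(\N(-2))=0$, so \eqref{second} gives $c_2(\N(-2))=0$. This means that $d=4m$, and so $p_a(C)=2m(m-1)+1$. If $h_\Gamma(2)\ge9$, then $h_\Gamma(i)\ge\min\{d,4i\}$ for all $i$, and $p_a(C)\le2m(m-1)$. So $h_\Gamma(2)\le8$, and $X$ lies on a pencil of quadrics.

Each quadric $Q$ of the pencil is smooth along $X$. Otherwise the section $dQ$ of $\N^*(2)$ vanishes on a set of dimension at least three. This set meets $x_1(X_2(p))$, because $\delta$ is a positive multiple of $H^2$. But on $X_2(p)$ we have $\langle dQ(x_1),\nu_1\rangle=Q[t_1,t_1,t_2]=Q(p)$, which is not zero for general $p$.

So the base locus of the pencil is smooth along $X$. Its singular locus is disjoint from $X$, hence of dimension at most two. Its section by a general $\p^5$ is then a smooth threefold, which contains the surface section of $X$ as a divisor. By the Lefschetz theorem this surface is a complete intersection. Hence $X$ is projectively normal.
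\end{proof}

\subsection{Trisecant hypersurfaces}

\begin{prop}\label{quadric}
If $Z$ is an eight-dimensional component of $\pi_3(I_3)$, then $Z$ is a quadric containing $X$.
\end{prop}

\begin{proof}
Now let $p$ be a general point \emph{of $Z$}, and let $g\in V^*$ be an equation of the tangent hyperplane to $Z$ at $p$. Let $\Sigma\subset X$ be the set where this hyperplane is tangent to $X$, so that $\dim\Sigma\le2$. Put
\[
W:=X_2(p),\qquad A:=X_3(p),
\]
and let $f\colon A\to W$ forget the last point.

Apply generic smoothness to a stratification of $\pi_r^{-1}(Z)$ by smooth subvarieties. It shows that the image of $d\pi_r$ contains $T_pZ$ at every point $y$ of $X_r(p)$. By Lemma \ref{tangent}\,\eqref{t2}, the coefficient of $t^{r-2}$ in any $\eta\in\R_y$ is then a multiple of $g$.

\smallskip
\emph{Step 1. The scheme $W$ is a normal irreducible Gorenstein fourfold, and $\omega_W=\OO(2e-14)$.} The variety $I_2$ is smooth, irreducible and dominant, and $p$ is general in a divisor. So $W$ is a local complete intersection of pure dimension four. If $\R_y\ne0$ at a point $y\in W$, then $g\in\R_y$, so $x_1\in\Sigma$. Thus the singular locus of $W$ has dimension at most two, and $W$ is normal. It is connected by Lemma \ref{connected}.

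\smallskip
\emph{Step 2. The scheme $A$ is reduced and Gorenstein of pure dimension three, and $\omega_A=\OO(3e-21)$.} The components of $I_3$ meeting $A$ map onto $Z$. So the lines of $A$ lie in $Z$, and the components of $A$ have dimension at least three. Let $y=(\ell,x_1,x_2,x_3)$ be a general point of one of them. Then no $x_i$ lies in $\Sigma$. If $\R_y$ contained a nonzero constant $\eta$, it would contain $t\eta$. Then $\eta$ would be a multiple of $g$, and $x_1\in\Sigma$. So $\dim\R_y\le1$. It follows that $A$ is smooth of dimension three at $y$, and that
\[
\R_y=\langle\eta\rangle,\qquad\eta(t)=\eta_0+tg.
\]
By Remark \ref{distinct} the $x_i$ are distinct. Since they are not in $\Sigma$, Lemma \ref{tangent}\,\eqref{t1} shows that $\eta_0$ and $g$ are linearly independent.

The tangent space to $I_3$ at $y$ has dimension $3+8=11$. So near $A$ the scheme $I_3$ has the expected dimension, and it is a reduced local complete intersection. In particular $\pi_3$ factors through $Z$ there, and $A$ is cut out in $I_3$ by a regular sequence of eight functions. The claim follows from \eqref{canonical}.

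\smallskip
\emph{Step 3. The map $f$ is birational onto its image $S$, and the section $g(v)$ of $\OO_W(1)$ vanishes to order at least two along each component of $S$.} Keep $y$ as in Step 2. By Lemma \ref{tangent}\,\eqref{t3}, at a point $q=v+tp$ different from the $x_i$, the image of $d\pi_3$ is the hyperplane $\eta(t)=0$. In particular
\begin{equation}\label{gauss}
\text{the Gauss map of $Z$ along $\ell$ is }t\mapsto\eta_0+tg.
\end{equation}
If $f$ were not generically injective, then the general line of a component of $Y_3$ through such a point $y$ would meet $X$ in a fourth point $x_4$, distinct from the others. The image of $d\pi_3$ at $(y,x_4)$ would then lie in $\hat T_{x_4}+\hat\ell$, which has codimension at least two. So $f$ is generically injective.

The section $g(v)$ vanishes on $S$, because the lines of $A$ lie in $Z$. Let $(\dot v,\dot t_1,\dot t_2)$ be tangent to the cone over $W$ at the smooth point $f(y)$. Then $\dot v+\dot t_ip\in\hat T_{x_i}$, so $\eta(t_i)(\dot v)=0$ for $i=1,2$. Subtracting, we get $g(\dot v)=0$, as required.

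\smallskip
\emph{Step 4. The case in which $g(v)$ is not identically zero on $W$.} Let $m\ge2$ be the least order of $g(v)$ along the components of $S$. Put
\[
\mathcal L:=\omega_A\otimes f^*\omega_W^{-1}=\OO_A(e-7).
\]
At the generic points of $A$, adjunction identifies $\mathcal L$ with the normal bundle of $S$ in $W$. So the term of order $m$ of $g(v)$ is a rational section $\gamma$ of $\mathcal L^{-m}(1)$, which is nonzero on some component.

We claim that $\gamma$ is regular. As in the construction of Kustin and Miller \cite{KM}, we use the surjection
\[
\mathcal Hom(\II_S,\OO_W)\to\mathcal Ext^1(\OO_S,\OO_W)=\omega_S\otimes\omega_W^{-1}.
\]
By Step 3, $f_*\mathcal L$ is a subsheaf of the target. Over a small open subset of $W$, choose a generator of $\mathcal L$ and lift it to a section $u$ of $\mathcal Hom(\II_S,\OO_W)$. This is a rational function with at most simple poles along $S$. The product $g(v)u^m$ has no poles in codimension one, so it is regular, as $W$ is normal. Its pull-back to $A$ is the value of $\gamma$ on the $m$-th power of the generator. This proves the claim.

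Hence $1-m(e-7)\ge0$, that is, $e\le7$. By Lemma \ref{seven}, $X$ lies on a quadric. This quadric contains all the trisecant lines, so it is $Z$.

\smallskip
\emph{Step 5. The case in which $g(v)$ is identically zero on $W$.} By Step 1, a unique component $\mathcal Z$ of $\pi_2^{-1}(Z)$ dominates $Z$. At its general point $\pi_2$ is smooth, and the line $\ell$ is tangent to $Z$ at $p$. So $\mathcal Z$ is tangent to the fibres of $I_2\to Y_2$. As $\dim\mathcal Z=\dim Y_2=12$, it does not dominate $Y_2$.

Let $(\ell,x_1,x_2)$ be a general point of $Y_2$. Then $\hat T_{x_1}+\hat T_{x_2}=V$, and $\pi_2$ is smooth at all the points of $\ell\setminus\{x_1,x_2\}$. A component of $\pi_2^{-1}(Z)$ through one of these points would dominate $Z$, so it would be $\mathcal Z$. Hence $\ell$ meets $Z$ only at $x_1$ and $x_2$, and in particular $X\subset Z$.

Let $\mu$ be the multiplicity of $Z$ along $X$. As $x_2$ varies, the direction of $\ell$ covers a dense subset of $\p(V/\hat T_{x_1})$. So $\ell$ is not in the tangent cone to $Z$ at $x_1$, nor, by symmetry, at $x_2$. Therefore $\deg Z=2\mu$.

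Finally, restrict the partial derivatives of an equation of $Z$ to a general line of $A$. By \eqref{gauss}, their greatest common divisor has degree $2\mu-2$. It vanishes to order at least $\mu-1$ at each of the three points $x_i$. So $3(\mu-1)\le2\mu-2$, and $\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{notriple}]
If $\dim\pi_3(I_3)\le7$, apply Proposition \ref{small}. Otherwise, by Proposition \ref{quadric}, a component of $I_3$ maps onto a quadric containing $X$. By Lemma \ref{fill}, $Y_4$ has no $s$-exceptional point for any $s$. So every $s$ extends, by Lemma \ref{trace}.
\end{proof}

\section{The classification}\label{sect:class}

\begin{theorem}\label{main}
Let $X\subset\p(V)=\p^9$ be a smooth nondegenerate sixfold. The following are equivalent:
\begin{enumerate}
\item\label{m1} $X$ is not quadratically normal;
\item\label{m2} $Y_4$ has an $s$-exceptional point, for some $s\in H^0(\OO_X(2))$;
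\item\label{m3} $X$ is the Peskine variety $F_\omega$ of a $3$-form $\omega\in\bw^3V^*$.
\end{enumerate}
In this case $\deg X=15$, $K_X=-3H$ and $h^1(\II_X(2))=1$.
\end{theorem}

\begin{proof}
Suppose that $s$ does not extend. By Theorem \ref{notriple} the trisecant lines fill $\p(V)$, so Lemma \ref{trace} gives \eqref{m2}. Theorem \ref{form} shows that \eqref{m2} implies \eqref{m3}. If \eqref{m3} holds, then $\II_X(4)$ has the resolution \eqref{resolution}, by \cite{BE}, and so $H^1(\II_X(2))\simeq H^1(\Omega^1_{\p(V)})\simeq\CC$. The degree and the canonical class were found in the proof of Theorem \ref{form}.
\end{proof}

\begin{coro}\label{hilb}
A smooth sixfold in $\p^9$ with the Hilbert polynomial of a Peskine variety is a Peskine variety. In particular, the Peskine varieties form a connected component of the Hilbert scheme of smooth subvarieties of $\p^9$.
\end{coro}

\begin{proof}
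The Picard group of the sixfold is generated by $H$, so the Hilbert polynomial gives $K_X=-3H$. By Kodaira vanishing, $h^0(\OO_X(1))=10$ and $h^0(\OO_X(2))=56$. Since $X$ is linearly normal, the first equality shows that it is nondegenerate. The second shows that it is not quadratically normal, so Theorem \ref{main} applies. Finally, the Peskine varieties are parametrised by an open subset of $\bw^3V^*$.
\end{proof}

\medskip
{\sc Problem.} Prove, without assuming Hartshorne's conjecture, that a smooth variety of codimension $c\ge4$ and dimension $3(c-1)$ is quadratically normal. The proofs of Lemmas \ref{fill}, \ref{trace} and \ref{singular} and of Proposition \ref{one} do not depend on the codimension. Those of Propositions \ref{bound} and \ref{eight} and of Theorem \ref{notriple} use $c=3$ in an essential way.
\medskip

Table \ref{table} lists the cases met in the proof. In the last column, $(d_1,d_2,d_3)$ stands for a general complete intersection of that type.

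\begin{table}[htbp]
\begin{center}
\begin{tabular}{|p{2.5cm}|p{2.1cm}|p{1.7cm}|p{4cm}|}
\hline
union of the trisecant lines & exceptional quadrisecants & $h^1(\II_X(2))$ & examples\\
\hline\hline
dimension $\le7$ & no & $0$ & $G(2,5)$; $(2,2,m)$, $m\ge2$\\
\hline
a quadric & no & $0$ & $(2,3,3)$\\
\hline
$\p^9$ & no & $0$ & $(3,3,3)$\\
\hline
$\p^9$ & yes & $1$ & the Peskine varieties only\\
\hline
\end{tabular}
\end{center}
\caption{Smooth nondegenerate sixfolds in $\p^9$.}\label{table}
\end{table}

\end{document}
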